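\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\sign}{\operatorname{sign}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title{Hilbert's seventeenth problem and ranks of self-dual matrix factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

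\begin{abstract}
We prove that a real polynomial $f$ is nonnegative if and only if $A^T I_{p,q} A = f I_{p,q}$ for some square matrix $A$ of polynomials and some $p \neq q$. This is a version of Artin's theorem with no denominators. Such an identity is a self-dual matrix factorization of $f$. We show that these factorizations satisfy the rank conjecture of Buchweitz-Greuel-Schreyer, in a sharp form that extends the Hurwitz-Radon theorem to arbitrary singularities. We also show that, away from $2$, symmetric matrix factorizations of $f$ account for all of the $KO$-theory of the set where $f \neq 0$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Q = \R[x_1, \dots, x_n]$, and let $f \in Q$ be nonconstant. A \emph{matrix factorization} of $f$ is a pair $(A,B)$ of square matrices over $Q$ with $AB = BA = fI$. Transposition gives a duality on matrix factorizations. Brown-Walker use this duality in \cite{BW} to compute the canonical pairing on Hochschild homology, sign included. Here we study the factorizations that are equal to their own duals.

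Write $I_{p,q}$ for the diagonal matrix with $p$ entries $1$ and $q$ entries $-1$. A \emph{self-dual factorization of $f$ of signature $p-q$} is a square matrix $A$ over $Q$ such that
\begin{equation}\label{sim}
A^T I_{p,q} A = f I_{p,q}.
\end{equation}
The pair $(A, I_{p,q} A^T I_{p,q})$ is then a matrix factorization of $f$. If $f$ takes a negative value, Sylvester's law of inertia forces $p = q$. So an identity \eqref{sim} with $p \neq q$ certifies that $f$ is nonnegative. Our goal is to prove that such a certificate always exists, and to determine how large its signature must be.

\subsection{Background on sums of squares and on ranks}

A solution of \eqref{sim} with $q=0 < p$ exists exactly when $f$ is a sum of squares of polynomials. Hilbert showed that a nonnegative polynomial need not be such a sum, and Artin \cite{Artin} showed that it is always a sum of squares of rational functions. One cannot trade the denominators for a power of $f$: Stengle \cite{Stengle} found a nonnegative form no odd power of which is a sum of squares. Our first result says that denominators become unnecessary if we allow $q>0$.

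\begin{thm}\label{thmA}
The polynomial $f$ is nonnegative on $\R^n$ if and only if it has a self-dual factorization of nonzero signature. In this case, the signatures that occur are precisely the multiples of a power of two $s(f)$, and $s(f) \leq 2^{3n/2+7}$.
\end{thm}

Suppose now that $f(0)=0$ and that $0$ is a critical point of $f$. Let $c$ be the codimension in $\C^n$ of the germ at $0$ of the complex critical locus, so that $c=n$ for an isolated singularity. Over the local ring at $0$, a matrix factorization is the direct sum of copies of $(1,f)$ and $(f,1)$ and of a \emph{reduced part}, whose entries vanish at $0$. The following is the central open problem on the size of matrix factorizations; see \cite{BW2} for a recent discussion.

\begin{conj}[Buchweitz-Greuel-Schreyer \cite{BGS}]\label{conjBGS}
A nonzero reduced matrix factorization of $f$ has size at least $2^{\lfloor (c-1)/2 \rfloor}$.
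\end{conj}

The conjecture is classical for quadrics. For recent work nearby, see the linear bound for Ulrich bundles in \cite{LRT} and the exponential bound for differential modules with a flag in characteristic $2$ in \cite{V}.

Let $\phi(m)$ be the number of integers $i$ with $0<i\leq m$ and $i \equiv 0,1,2,4 \pmod 8$. Note that $\phi(m) \geq \lfloor m/2 \rfloor$.

\begin{thm}\label{thmB}
With $f$ and $c$ as above, the signature of every self-dual factorization of $f$ is divisible by $2^{\phi(c-1)}$. If the signature is nonzero, then the reduced part has size at least $2^{\phi(c-1)}$. In particular, Conjecture \ref{conjBGS} holds for these factorizations.
\end{thm}

When $f = x_1^2 + \cdots + x_n^2$, $q=0$, and $A$ is linear, this is the bound of Hurwitz and Radon, and their matrices show that it is attained. By Theorem \ref{thmA}, factorizations of nonzero signature exist for every nonnegative $f$. If $f$ is a nonnegative form that defines a smooth complex projective hypersurface, the two theorems give
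$$
2^{\phi(n-1)} \leq s(f) \leq 2^{3n/2+7},
$$
whatever the degree of $f$.

There is a second kind of self-duality. A \emph{symmetric factorization} of $f$ is a matrix factorization $(A,B)$ with $A = A^T$. On the set $U = \{a \in \R^n : f(a) \neq 0\}$, the positive and negative eigenspaces of $A$ form vector bundles $E_+(A)$ and $E_-(A)$.

\begin{thm}\label{thmC}
For every $\xi \in KO(U)$, there are an integer $j \geq 0$ and a symmetric factorization $(A,B)$ of $f$ such that $[E_+(A)] - [E_-(A)] = 2^j \xi$.
\end{thm}

The Chern characters that enter the Hirzebruch-Riemann-Roch formula of \cite{PV, BW} usually span only a small part of the vanishing cohomology of a complex singularity. For a weighted homogeneous isolated singularity, symmetric factorizations of the real part reach all of it, after adding squares of new variables (Corollary \ref{corlattice}).

\subsection{Outline of the proofs}

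Write $Q_f = Q[1/f]$, and write $W(-)$ for the Witt group. The argument has three steps.
\begin{enumerate}
\item Every class in $W(Q_f)$ is represented by a symmetric factorization. For a constant form $\varphi$, the relation $[\varphi] = [f\varphi]$ in $W(Q_f)$ is always witnessed by a self-dual factorization (Theorem \ref{thmalg}).
\item Theorems \ref{thmA} and \ref{thmC} follow from (1) and the known comparison of $W(Q_f)$ with $KO(U)$ (Section \ref{secproof}).
\item The complex Milnor fiber receives a conjugation-equivariant map from $S^{c-1}$. Pulling \eqref{sim} back along it gives a relation in $KO(\RP^{c-1})$, and this proves Theorem \ref{thmB} (Section \ref{secHR}).
\end{enumerate}

The closest earlier results are those of Mah\'e \cite{Mahe}, Brumfiel \cite{Brumfiel}, and Karoubi-Schlichting-Weibel \cite{KSW}. Applied to $Q_f$, they give Theorems \ref{thmA} and \ref{thmC} with $f$ replaced by an unspecified odd power of $f$. The new point is the descent to $f$ itself. It rests on Gille's d\'evissage theorem \cite{Gille} and on the regularity of $Q$.

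The use of equivariant topology to bound invariants of quadratic forms goes back to Dai-Lam-Peng \cite{DLP}, and the bundle $V(h)$ of Section \ref{secHR} is taken from \cite{KSW}. Brown \cite{Brown} relates real matrix factorizations without duality to the $KO$-theory of real Milnor fibers. Matrix factorizations with duality appear in work of Hori-Walcher \cite{HW}.

These results fall short of Conjecture \ref{conjBGS} in general, since Theorem \ref{thmB} gives no bound in signature zero. We also obtain no bound on $q$, or on the degrees of the entries of $A$, in Theorem \ref{thmA}.

\section{Generalities on Witt groups}

In this section and the next, $k$ is any field of characteristic different from $2$. We let $Q = k[x_1, \dots, x_n]$, fix a nonconstant $f \in Q$, and set $R = Q/f$. We do not assume that $f$ is reduced.

\subsection{Witt groups of exact categories}

Let $\cE$ be an exact category with a duality $(-)^\#$, in which $2$ is invertible; see \cite{Balmer}. A \emph{space} is an object $M$ with a nondegenerate symmetric form. We write $-M$ for the same object with the opposite form, and $H(E) = E \oplus E^\#$ for the hyperbolic space on an object $E$. Since $2$ is invertible, $M \perp -M \cong H(M)$.

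A \emph{sublagrangian} of $M$ is an admissible subobject $S$ that is also an admissible subobject of $S^\perp$. The space $S^\perp/S$ is then called a \emph{reduction} of $M$, and $M$ is \emph{metabolic} if $0$ is a reduction of $M$. The Witt group $W(\cE)$ is the monoid of isometry classes of spaces modulo the metabolic ones. A space and its reductions have the same class. We need the following converse.

\begin{lem}\label{lemred}
If $[M]=[N]$ in $W(\cE)$, then $N$ is a reduction of $M \perp H(E)$ for some object $E$.
\end{lem}

\begin{proof}
Since $[M \perp -N] = 0$, there is a metabolic space $P$ such that $M \perp -N \perp P$ is metabolic. We have
$$
M \perp H(N \oplus P) \cong (M \perp -N \perp P) \perp -P \perp N.
$$
The first two summands on the right are metabolic, so $N$ is a reduction.
\end{proof}

For a ring $\Lambda$, the group $W(\Lambda)$ is the Witt group of finitely generated projective $\Lambda$-modules. Let $\bH$ denote the hyperbolic plane. Finitely generated projective $Q$-modules are free, and finitely generated projective $Q_f$-modules are stably free. So, over either ring, $[V]=[V']$ if and only if $V \perp \bH^a \cong V' \perp \bH^b$ for some $a$ and $b$.

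By a theorem of Karoubi \cite{Karoubi}, $W(k) \to W(Q)$ is an isomorphism. Anisotropic forms stay anisotropic over purely transcendental extensions, so $W(k) \to W(k(x_1, \dots, x_n))$ is injective. Hence
\begin{equation}\label{inj}
W(Q) \to W(Q_f) \text{ is injective.}
\end{equation}

\subsection{D\'evissage}

Let $\cT$ be the category of finitely generated $Q$-modules that have projective dimension at most $1$ and are killed by a power of $f$. It is an exact category with the duality
$$
T^\# = \Hom_Q(T, Q_f/Q) \cong \Ext^1_Q(T,Q).
$$
Let $\cM \subseteq \cT$ consist of the modules killed by $f$. These are the maximal Cohen-Macaulay $R$-modules. Identifying $f^{-1}Q/Q$ with $R$, we see that the duality on $\cM$ is $\Hom_R(-,R)$.

We use two results on triangulated Witt groups.
\begin{itemize}
\item (Balmer \cite{Balmer}) If $\cE$ is idempotent complete, the natural map $W(\cE) \to W^0(D^b(\cE))$ is an isomorphism.
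\item (Gille \cite{Gille}) Let $\Lambda$ be a Gorenstein $\Z[1/2]$-algebra of finite Krull dimension, and let $J$ be generated by a regular sequence of length $l$. Then restriction of scalars induces an isomorphism $\widetilde W^i(\Lambda/J) \to \widetilde W^{i+l}_J(\Lambda)$ from the coherent Witt groups of $\Lambda/J$ to the coherent Witt groups of $\Lambda$ with support in $V(J)$.
\end{itemize}

\begin{prop}\label{propdev}
The inclusion $\cM \subseteq \cT$ induces an isomorphism $W(\cM) \to W(\cT)$.
\end{prop}

\begin{proof}
Both $\cM$ and $\cT$ are closed under extensions, summands, and kernels of surjections. If $N$ is a finitely generated $Q/f^a$-module, then free $Q/f^a$-modules and high syzygies of $N$ over $Q/f^a$ lie in $\cT$, and they lie in $\cM$ when $a=1$.

It follows that $D^b(\cM)$ is the bounded derived category of finitely generated $R$-modules, with duality $\mathbf{R}\Hom_R(-,R)$. Likewise, $D^b(\cT)$ is the bounded derived category of finitely generated $Q$-modules supported on $V(f)$. By the Artin-Rees lemma, this is the full subcategory of $D^b(Q)$ of complexes with homology supported on $V(f)$, and its duality is $\mathbf{R}\Hom_Q(-,Q)[1]$.

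By Balmer's theorem, our map is therefore the map $\widetilde W^0(R) \to \widetilde W^1_{(f)}(Q)$ induced by restriction of scalars. This is an isomorphism by Gille's theorem.
\end{proof}

\section{Witt classes of matrix factorizations}

\subsection{Lattices}

Let $(V,h)$ be a space over $Q_f$. A \emph{lattice} in $V$ is a finitely generated projective $Q$-submodule $L$ with $L[1/f] = V$ and $h(L,L) \subseteq Q$. If $V$ is free, we obtain a lattice by multiplying a basis by a high power of $f$. Set
$$
L^\vee = \{v \in V : h(v,L) \subseteq Q\} \cong \Hom_Q(L,Q) \quad \text{and} \quad \Delta(L) = L^\vee/L.
$$
Then $\Delta(L)$ lies in $\cT$, and $h$ induces a form on it with values in $Q_f/Q$. Dualizing the resolution $L \to L^\vee$ shows that this form is nondegenerate. We call $L$ \emph{unimodular} if $\Delta(L)=0$. The next lemma is the classical construction of the boundary map for Witt groups; compare \cite{Karoubi}.

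\begin{lem}\label{lemlat}
Let $L$ be a lattice in $V$.
\begin{enumerate}
\item The rule $L' \mapsto L'/L$ is a bijection from lattices containing $L$ to sublagrangians of $\Delta(L)$ in $\cT$. The corresponding reduction is $\Delta(L')$.
\item For every $T \in \cT$, some hyperbolic space over $Q_f$ contains a lattice $L_T$ with $\Delta(L_T) \cong H(T)$.
\item If $L'$ is a lattice in $V'$ and $[V]=[V']$ in $W(Q_f)$, then $[\Delta(L)] = [\Delta(L')]$ in $W(\cT)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $L \subseteq L'$, then all quotients in the chain $L \subseteq L' \subseteq (L')^\vee \subseteq L^\vee$ lie in $\cT$, and $(L'/L)^\perp = (L')^\vee/L$. Conversely, let $S$ be a sublagrangian, with preimage $L'$ in $L^\vee$. Then $L^\vee/L' = \Delta(L)/S$ has projective dimension at most $1$, so $L'$ is projective. Since $S$ is isotropic, $h(L',L') \subseteq Q$.

(2) Choose a projective resolution $0 \to G_1 \to G_0 \to T \to 0$. Inside $H(G_0[1/f])$, the lattice $L_T = G_1 \oplus G_0^*$ has dual $G_0 \oplus G_1^*$. Thus $\Delta(L_T) = T \oplus T^\#$, with the hyperbolic form.

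(3) The hyperbolic plane has a unimodular lattice, so after adding hyperbolic planes we may assume $V=V'$. For $a \gg 0$, the lattice $f^aL$ is contained in both $L$ and $L'$. By (1), both $\Delta(L)$ and $\Delta(L')$ are reductions of $\Delta(f^aL)$.
\end{proof}

\subsection{Descent from $Q_f$ to $Q$}

\begin{thm}\label{thmalg}
\leavevmode
\begin{enumerate}
\item Every class in $W(Q_f)$ is the class of $A$ for some symmetric factorization $(A,B)$ of $f$.
\item Let $\varphi$ be an invertible symmetric matrix over $k$. Then $[\varphi] = [f\varphi]$ in $W(Q_f)$ if and only if, for some $m \geq 0$, there is a square matrix $A$ over $Q$ with
$$
A^T (\varphi \perp \bH^m) A = f \cdot (\varphi \perp \bH^m).
$$
\end{enumerate}
\end{thm}

\begin{proof}
(1) Represent the class by a free space $V$, and choose a lattice $L$ in $V$. By the surjectivity in Proposition \ref{propdev}, $[\Delta(L)] = [N]$ for a space $N$ in $\cM$. By Lemma \ref{lemred}, $N$ is a reduction of $\Delta(L) \perp H(T)$ for some $T \in \cT$. This space is $\Delta(L \perp L_T)$, so Lemma \ref{lemlat}(1) gives a lattice $L' \supseteq L \perp L_T$ with $\Delta(L') \cong N$.

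Let $A$ be the Gram matrix of a basis of $L'$. It is symmetric, and it represents $[V]$. Its cokernel is $N$, which is killed by $f$. Hence $B = fA^{-1}$ has entries in $Q$.

(2) Suppose $A$ exists. Taking determinants shows that $A$ is invertible over $Q_f$. Since $f\bH \cong \bH$ over $Q_f$, we get $[\varphi] = [f\varphi]$.

For the converse, let $\Phi$ be any invertible symmetric $r \times r$ matrix over $k$, and let $L_\Phi$ be the lattice $Q^r$ in the space $(Q_f^r, f\Phi)$. Its dual is $f^{-1}Q^r$. So $\Delta(L_\Phi)$ is the space $\Phi_R = (R^r, \Phi)$ in $\cM$.

Assume $[\varphi] = [f\varphi]$. The space $\varphi$ has a unimodular lattice, so $[\varphi_R] = 0$ in $W(\cT)$ by Lemma \ref{lemlat}(3). By the injectivity in Proposition \ref{propdev}, $[\varphi_R]=0$ in $W(\cM)$. Lemma \ref{lemred}, applied in $\cM$, shows that $\varphi_R \perp H(E)$ is metabolic for some $E \in \cM$.

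Since $f$ kills $E$, there is an exact sequence $0 \to S \to R^a \to E \to 0$ in $\cM$. In $H(R^a)$, the subobject $S \oplus 0$ has orthogonal $R^a \oplus E^\#$. It is therefore a sublagrangian, with reduction $H(E)$.

Put $\Phi = \varphi \perp \bH^a$, and let $r$ be its size. We have shown that $\Delta(L_\Phi) = \varphi_R \perp H(R^a)$ has a metabolic reduction. Applying Lemma \ref{lemlat}(1) twice, we find a unimodular lattice $L' \supseteq L_\Phi$.

Now $L'$ is a space of rank $r$ over $Q$, whose class in $W(Q_f)$ is $[f\Phi] = [\Phi]$. By \eqref{inj}, there is an isometry $L' \perp \bH^b \cong \Phi \perp \bH^b$ over $Q$ for some $b$. The inclusion $(Q^r, f\Phi) \to L'$ preserves the forms, and so does the map $\operatorname{diag}(1,f) : (Q^2, f\bH) \to (Q^2, \bH)$. We obtain a form-preserving $Q$-linear map
$$
\big(Q^{r+2b}, f \cdot (\Phi \perp \bH^b)\big) \longrightarrow L' \perp \bH^b \cong \big(Q^{r+2b}, \Phi \perp \bH^b\big).
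$$
Its matrix is the required $A$, with $m=a+b$.
\end{proof}

\begin{cor}\label{corthree}
Suppose $n \leq 3$, and suppose $f\varphi \cong \varphi$ over $k(x_1, \dots, x_n)$. Then there is a matrix $A$ as in Theorem \ref{thmalg}(2).
\end{cor}

\begin{proof}
The Witt group of a regular domain of dimension at most $3$ containing $1/2$ injects into that of its fraction field \cite{BalmerWalter}. Apply this to $Q_f$.
\end{proof}

\section{Proof of Theorems \ref{thmA} and \ref{thmC}}\label{secproof}

We return to $k=\R$. Splitting a form into its positive and negative definite parts over $U$ defines a homomorphism
$$
\gamma : W(Q_f) \to KO(U), \qquad [A] \mapsto [E_+(A)] - [E_-(A)].
$$
We use the following theorem, which holds for any real variety of dimension $n$. The first statement is due to Brumfiel \cite{Brumfiel}, and the bound is due to Karoubi-Schlichting-Weibel \cite{KSW}.

\begin{thm}\label{thmKSW}
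The kernel and cokernel of $\gamma$ are $2$-primary torsion groups. The kernel is killed by $2^{\kappa(n)}$, where $\kappa(n) = 3 + 4\lceil (n-2)/8 \rceil + \phi(2n)$.
\end{thm}

Since $\phi(2n) \leq n+1$, we have $\kappa(n) \leq 3n/2+7$.

\begin{proof}[Proof of Theorem \ref{thmA}]
We saw in the introduction that a factorization of nonzero signature forces $f \geq 0$.

Set $\omega = \langle 1 \rangle - \langle f \rangle \in W(Q_f)$. Over $\R$ we have $\bH \cong I_{1,1}$. So Theorem \ref{thmalg}(2) says that $f$ has a self-dual factorization of signature $\sigma$ if and only if $\sigma\omega = 0$.

If $f \geq 0$, then $f$ is positive on $U$, so $\gamma(\omega)=0$. By Theorem \ref{thmKSW}, the order $s(f)$ of $\omega$ divides $2^{\kappa(n)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Theorem \ref{thmKSW}, $2^j\xi = \gamma(w)$ for some $j$ and some $w \in W(Q_f)$. Represent $w$ by a symmetric factorization, using Theorem \ref{thmalg}(1).
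\end{proof}

In particular, every locally constant function $U \to \Z$ becomes the signature function of a symmetric factorization after multiplication by a power of $2$. We also get a statement about complex singularities.

\begin{cor}\label{corlattice}
Let $g \in \C[z_1, \dots, z_m]$ be weighted homogeneous with an isolated singularity, where $m>1$ and $m \equiv 1 \pmod 4$. Let $F = g^{-1}(1)$, and let $f = \operatorname{Re} g$, a polynomial on $\R^{2m}$. Then $H^{m-1}(F; \mathbb{Q})$ is spanned by the degree $m-1$ components of the Pontryagin characters of the bundles $E_+(A)|_F$, as $(A,B)$ runs over the symmetric factorizations of $f$.
\end{cor}

\begin{proof}
The map $g$ is a fiber bundle over the half-plane $\operatorname{Re} t>0$. So the inclusion of $F$ in $\{f>0\}$ is a homotopy equivalence. The set $\{f>0\}$ is open and closed in $U$, so $KO(U) \to KO(F)$ is surjective.

The Pontryagin character identifies $KO(F) \otimes \mathbb{Q}$ with $\bigoplus_i H^{4i}(F;\mathbb{Q})$. Since $E_+(A) \oplus E_-(A)$ is trivial, the claim follows from Theorem \ref{thmC}.
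\end{proof}

The condition on $m$ can always be arranged by adding squares of new variables to $g$.

\section{Extending the Hurwitz-Radon theorem}\label{secHR}

\subsection{The bundle attached to a form}

Let $Y$ be a finite CW complex with a free cellular involution $\iota$, and let $\lambda$ be the associated real line bundle on $Y/\iota$. Call a continuous map $h$ from $Y$ to a space of complex vectors or matrices \emph{equivariant} if $h(\iota y) = \overline{h(y)}$. The next lemma is a special case of the results of \cite[Section 2]{KSW}.

\begin{lem}\label{lembundle}
Every equivariant map $h$ from $Y$ to invertible symmetric $r \times r$ matrices determines a real vector bundle $V(h)$ on $Y/\iota$, up to isomorphism. This construction commutes with restriction and has the following properties.
\begin{enumerate}
\item If $g : Y \to GL_r(\C)$ is equivariant, then $V(g^Thg) \cong V(h)$.
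\item If $h$ is a constant real matrix with $p$ positive and $q$ negative eigenvalues, then $V(h) \cong \R^p \oplus \lambda^{\oplus q}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $y \in Y$, let $\Omega_y$ be the set of $r$-dimensional real subspaces of $\C^r$ on which $h(y)$ is real and positive definite. This is a homogeneous space $O(r,\C)/O(r)$, which is contractible by the polar decomposition.

The spaces $\Omega_y$ form a fiber bundle over $Y$, and complex conjugation carries $\Omega_y$ to $\Omega_{\iota y}$. The quotient bundle over $Y/\iota$ has contractible fibers, so it has a section, unique up to homotopy. A section is a continuous family of subspaces $V_y \in \Omega_y$ with $V_{\iota y} = \overline{V_y}$. Define $V(h)$ to be the quotient of $\{(y,v) : v \in V_y\}$ by the involution $(y,v) \mapsto (\iota y, \bar v)$.

For (1), multiplication by $g$ carries such a family for $g^Thg$ to one for $h$. For (2), we may assume $h = I_{p,q}$ by (1), and we take $V_y = \R^p \oplus i\R^q$.
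\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

Let $f$ and $c$ be as in Theorem \ref{thmB}. For small $\epsilon>0$ and real $t$ with $0<|t| \ll \epsilon$, consider the complex Milnor fiber
$$
F_t = \{z \in \C^n : |z|<\epsilon, \ f(z)=t\}.
$$
It is stable under complex conjugation. We need two classical facts.
\begin{itemize}
\item (Kato-Matsumoto \cite{KM}; Milnor for $c=n$) The space $F_t$ is $(c-2)$-connected.
\item (Adams \cite{Adams}) The class $\lambda-1$ has order $2^{\phi(m)}$ in $KO(\RP^m)$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thmB}]
Fix a small $t<0$, and give $S^{c-1}$ the antipodal involution. It has a cell structure with one pair of cells, exchanged by the involution, in each dimension up to $c-1$. Since $F_t$ is $(c-2)$-connected, we can build an equivariant map $u : S^{c-1} \to F_t$ one pair of cells at a time.

Let $A$ satisfy \eqref{sim}. Its coefficients are real, so $g = A \circ u$ is equivariant, and
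$$
g^T I_{p,q}\, g = t I_{p,q}.
$$
The right side has $q$ positive and $p$ negative eigenvalues. Lemma \ref{lembundle} gives
$$
\R^p \oplus \lambda^{\oplus q} \cong \R^q \oplus \lambda^{\oplus p}
$$
on $\RP^{c-1}$. Hence $(p-q)(\lambda-1)=0$, and $2^{\phi(c-1)}$ divides $p-q$.

Now let $B = I_{p,q}A^TI_{p,q}$. Since $f(0)=0$, the image of $A(0)$ is totally isotropic for $I_{p,q}$. Thus $\rank B(0) = \rank A(0) \leq \min(p,q)$. The reduced part of $(A,B)$ therefore has size
$$
p+q-\rank A(0) - \rank B(0) \geq |p-q|.
$$
This is at least $2^{\phi(c-1)}$ when $p \neq q$.
\end{proof}

\begin{rem}
Let $f$ be a nonnegative ternary form that defines a smooth complex curve. By a theorem of Hilbert, $f$ is a sum of four squares of rational functions, so $fI_{4,0} \cong I_{4,0}$ over $\R(x_1,x_2,x_3)$. Corollary \ref{corthree} and Theorem \ref{thmB} then show that $s(f)=4$.

On the other hand, Corollary \ref{corthree} fails for $n=10$. For $f = x_1^2 + \cdots + x_{10}^2$, we have $fI_{16,0} \cong I_{16,0}$ over the field of rational functions, because $I_{16,0}$ is a Pfister form that represents $f$. But $2^{\phi(9)}=32$.
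\end{rem}

\subsection{Symmetric factorizations}

The same method shows that the power of $2$ in Theorem \ref{thmC} cannot be dropped.

\begin{thm}\label{thmsym}
Suppose $f$ is homogeneous of degree at least $2$, with $c \geq 2$. Let $A$ be a symmetric matrix over $Q$ whose determinant divides a power of $f$. If $a,b \in \R^n$ satisfy $f(a)f(b)>0$, then
$$
\sign A(a) \equiv \sign A(b) \pmod{2^{\phi(c-2)+1}}.
$$
\end{thm}

\begin{proof}
The signature of $A$ is constant along rays in $U$. So we may rescale $a$ and $b$ to lie on the same Milnor fiber $F_t$.

Let $Y = S^{c-2} \times [0,1]$, with the antipodal involution on the first factor. Map its two ends to $a$ and $b$. This is equivariant because $a$ and $b$ are real. The remaining cells of $Y$ are permuted freely and have dimension at most $c-1$, so the map extends to an equivariant map $u : Y \to F_t$.

The matrix $A$ is invertible on $F_t$. The bundle $V(A \circ u)$ on $\RP^{c-2} \times [0,1]$ has isomorphic restrictions to the two ends. By Lemma \ref{lembundle}(2) and Adams' theorem, the numbers of negative eigenvalues of $A(a)$ and $A(b)$ agree modulo $2^{\phi(c-2)}$.
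\end{proof}

We end with an application to definite determinantal representations of hyperbolic polynomials. For quadrics, such representations are studied by means of Clifford algebras in \cite{NT}.

\begin{cor}
Suppose $f$ is homogeneous of degree at least $2$, with $c \geq 3$. Suppose $f^r = \det A$, where $A$ is a real symmetric matrix of linear forms that is positive definite at some point $e$. Then $2^{\phi(c-2)-1}$ divides $r$.
\end{cor}

\begin{proof}
After a constant congruence, we may assume that $A(e)$ is a positive scalar matrix. Since $c \geq 2$, the form $f$ is reduced. So, for general $a \in \R^n$, the roots of $f(a+se)$ are simple. They are real, and each corresponds to an eigenvalue of $A(a)$ of multiplicity $r$.

For $s \gg 0$, the matrix $A(a+se)$ is positive definite. For $s$ just below the second largest root, it has $2r$ negative eigenvalues. The form $f$ has the same sign at these two points, so Theorem \ref{thmsym} shows that $2^{\phi(c-2)+1}$ divides $4r$.
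\end{proof}

\begin{thebibliography}{BaW02}

\bibitem[Ada62]{Adams} J. F. Adams, \emph{Vector fields on spheres}, Ann. of Math. \textbf{75} (1962).

\bibitem[Art27]{Artin} E. Artin, \emph{\"Uber die Zerlegung definiter Funktionen in Quadrate}, Abh. Math. Sem. Univ. Hamburg \textbf{5} (1927).

\bibitem[Bal01]{Balmer} P. Balmer, \emph{Triangular Witt groups. Part II: From usual to derived}, Math. Z. \textbf{236} (2001).

\bibitem[BaW02]{BalmerWalter} P. Balmer and C. Walter, \emph{A Gersten-Witt spectral sequence for regular schemes}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002).

\bibitem[Bro16]{Brown} M. K. Brown, \emph{Kn\"orrer periodicity and Bott periodicity}, Doc. Math. \textbf{21} (2016).

\bibitem[BWa]{BW} M. K. Brown and M. E. Walker, \emph{A proof of a conjecture of Shklyarov}, arXiv preprint (2019).

\bibitem[BWb]{BW2} M. K. Brown and M. E. Walker, \emph{Ranks of matrix factorizations and sheaf cohomology}, arXiv preprint (2024).

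\bibitem[Bru84]{Brumfiel} G. W. Brumfiel, \emph{Witt rings and $K$-theory}, Rocky Mountain J. Math. \textbf{14} (1984).

\bibitem[BGS87]{BGS} R.-O. Buchweitz, G.-M. Greuel, and F.-O. Schreyer, \emph{Cohen-Macaulay modules on hypersurface singularities II}, Invent. Math. \textbf{88} (1987).

\bibitem[DLP80]{DLP} Z. D. Dai, T. Y. Lam, and C. K. Peng, \emph{Levels in algebra and topology}, Bull. Amer. Math. Soc. \textbf{3} (1980).

\bibitem[Gil02]{Gille} S. Gille, \emph{On Witt groups with support}, Math. Ann. \textbf{322} (2002).

\bibitem[HW08]{HW} K. Hori and J. Walcher, \emph{D-brane categories for orientifolds: the Landau-Ginzburg case}, J. High Energy Phys. (2008).

\bibitem[Kar75]{Karoubi} M. Karoubi, \emph{Localisation de formes quadratiques I, II}, Ann. Sci. \'Ecole Norm. Sup. \textbf{7} (1974) and \textbf{8} (1975).

\bibitem[KSW16]{KSW} M. Karoubi, M. Schlichting, and C. Weibel, \emph{The Witt group of real algebraic varieties}, J. Topol. \textbf{9} (2016); arXiv:1506.03862.

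\bibitem[KM75]{KM} M. Kato and Y. Matsumoto, \emph{On the connectivity of the Milnor fiber of a holomorphic function at a critical point}, Manifolds--Tokyo 1973, Univ. Tokyo Press, 1975.

\bibitem[LRT26]{LRT} A. F. Lopez, D. Raychaudhury, and Y. Takahashi, \emph{A linear lower bound on the Ulrich complexity of hypersurfaces}, arXiv:2607.03944.

\bibitem[Mah82]{Mahe} L. Mah\'e, \emph{Signatures et composantes connexes}, Math. Ann. \textbf{260} (1982).

\bibitem[NT12]{NT} T. Netzer and A. Thom, \emph{Polynomials with and without determinantal representations}, Linear Algebra Appl. \textbf{437} (2012).

\bibitem[PV12]{PV} A. Polishchuk and A. Vaintrob, \emph{Chern characters and Hirzebruch-Riemann-Roch formula for matrix factorizations}, Duke Math. J. \textbf{161} (2012).

\bibitem[Ste79]{Stengle} G. Stengle, \emph{Integral solution of Hilbert's seventeenth problem}, Math. Ann. \textbf{246} (1979).

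\bibitem[Van26]{V} K. VandeBogert, \emph{Carlsson's conjecture and the generalized total rank conjecture in characteristic two}, arXiv:2607.22844.

\end{thebibliography}

\end{document}
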